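\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\un}{\underline}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\win}{\un{w}^{\mathrm{in}}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}

\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{mprop}[mthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Light leaves and the size of the bad primes]{Light leaves and the size of the bad primes for Lusztig's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Libedinsky defined a map $F$ from certain light leaves to prime numbers, whose large values give counterexamples to Lusztig's conjecture. We prove that for the symmetric group $S_n$, with $n$ large, the image of $F$ contains every prime up to $n^{cn}$ and has at most $n^{2n}$ elements. Thus Lusztig's conjecture for $SL_n$ fails in every characteristic between $n$ and $n^{cn}$. The previous lower bounds were exponential in $n$. We also prove that every prime factor of the Fermat number $2^{2^r}+1$ is bad already in rank $O(r/\log r)$. Under Heath-Brown's conjecture on the least prime in an arithmetic progression, the same construction shows that the largest bad prime grows doubly exponentially.
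\end{abstract}
\maketitle

\section{Introduction}

\subsection{Lusztig's conjecture and the bad primes}
Call a prime $p$ \emph{bad for $S_n$} if the $p$-canonical basis of the Hecke algebra of $S_n$ differs from the Kazhdan-Lusztig basis. This paper is about the following question.

\smallskip
\textbf{Q}: \emph{How many bad primes does $S_n$ have, and how large are they?}
\smallskip

Its interest comes from a theorem of Soergel \cite{So} (see also \cite[\S 7]{Wi1}). If $p>n$ is bad for $S_n$, then Lusztig's conjecture on the characters of the simple modules of restricted highest weight is false for $SL_n$ in characteristic $p$.

\subsection{Previous results}
Fiebig \cite{Fi} gave an explicit and very large bound above which Lusztig's conjecture holds. In the other direction, Williamson \cite{Wi1} (with an appendix written with Kontorovich and McNamara) proved that the largest bad prime grows at least exponentially in $n$.

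The best result we know of is due to Goertzen, Lacabanne, Tubbenhauer and Vaz \cite[Theorem 1C.1]{GLTV}. Using webs, they prove that every prime $p$ is bad in rank $O(\log p)$. They also show that almost all primes need rank at least a constant times $\sqrt{\log p}$. They suggest that this order might be attained along some sequence of primes, and that it could be optimal \cite[Remarks 1C.2 and 1D.3]{GLTV}.

\subsection{The image of the map $F$}
Let $\un w$ be a reduced expression in $S_n$, and suppose that $l$ is the only light leaf of degree zero from $\un w$ to some element $y$. Then $l\circ l^a$ multiplies the generator of lowest degree by an integer $\lambda(l)$. When $|\lambda(l)|\geq 2$, Libedinsky \cite{Li} defines $F(l)$ as its largest prime factor. His Theorem 2, found independently by Williamson, says that Lusztig's conjecture fails in characteristic $F(l)$ as soon as $F(l)>n$.

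Let $\mathcal F_n$ be the set of all the primes $F(l)$, for all reduced expressions in $S_n$. Our first theorem determines the order of growth of $\log|\mathcal F_n|$.

\begin{mthm}\label{A}
There is a constant $c>0$ such that the following holds for all large $n$.
\begin{enumerate}
\item Every integer $m$ with $2\leq m\leq n^{cn}$ equals $|\lambda(l)|$ for some leaf $l$ as above. In particular $\mathcal F_n$ contains every prime $p\leq n^{cn}$, and Lusztig's conjecture for $SL_n$ is false for every prime $p$ with $n<p\leq n^{cn}$.
\item The set $\mathcal F_n$ has at most $n^{2n}$ elements.
\end{enumerate}
\end{mthm}

In other words, every prime $p$ is a value of $F$ in rank $O(\log p/\log\log p)$, and for almost all primes this is best possible up to the constant.

\subsection{Fermat numbers}
To see more primes one has to use many leaves at once. We exhibit exponentially large blocks of intersection forms whose determinants can be factored by a recursion. For integers $r,b\geq 1$ put
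$$G(r,b)=(2^{2^r}-1)^2+b\,(2^{2^r}+1)^2 .$$
Note that $G(r,1)=2(2^{2^{r+1}}+1)$.

\begin{mthm}\label{B}
There is a constant $c>0$ such that, if $n$ is large and $2^rb\leq n^{cn}$, then every prime factor of $G(r,b)$ is bad for $S_n$. In particular, every prime factor of $2^{2^r}+1$ is bad in rank $O(r/\log r)$.
\end{mthm}

Let $P(n)$ be the largest bad prime for $S_n$. Theorem \ref{B} shows that an upper bound $P(n)\leq \exp(n^{O(1)})$ would force all the prime factors of $2^{2^r}+1$ to have only $r^{O(1)}$ digits. It also gives a lower bound under the following hypothesis, which Heath-Brown \cite{HB} conjectured in the stronger form $O(q\log^2q)$.

\smallskip
\textbf{(H)} \emph{There is a constant $A>0$ such that, for all large $q$, every invertible residue class modulo $q$ contains a prime smaller than $q(\log q)^A$.}

\begin{mcor}\label{C}
If \textup{(H)} holds, there is $c'>0$ such that $P(n)\geq 2^{\,n^{c'n}}$ for all large $n$.
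\end{mcor}

So, under (H), infinitely many primes are bad in rank $o(\log\log p)$, which is far below $\sqrt{\log p}$.

\subsection{An upper bound}
Say that $p$ is \emph{$D$-visible} in $S_n$ if some degree zero intersection form of a reduced expression has at most $D$ rows and has smaller rank over $\mathbb F_p$ than over $\Q$ (see Section \ref{forms}).

\begin{mprop}\label{D}
For all large $n$ and all $D\geq1$, the product of the $D$-visible primes is at most $2^{Dn^{2n}}$.
\end{mprop}

The case $D=1$ gives Theorem \ref{A}(2). Every bad prime is $2^{\binom n2}$-visible, so for large $n$ there are at most $2^{n^2}$ bad primes, and $P(n)\leq 2^{2^{n^2}}$. These last two estimates are of the kind already found in \cite{Fi} and \cite{GLTV}. The point of Proposition \ref{D} is the range where $D$ is small, in which a count over all reduced expressions is much too weak.

Question \textbf{Q} is not completely settled. We do not know where the number of all bad primes lies between $n^{\Theta(n)}$ and $2^{\Theta(n^2)}$, and we cannot remove (H) from Corollary \ref{C}. Nothing else in the paper uses (H). Our constants are effective but small, and we have not tried to optimize them.

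\subsection{The method}
We attach reduced expressions to graphs in such a way that $\lambda(l)$ counts orientations. Each edge is a letter that no relevant subexpression can use, and that therefore acts as multiplication by a root. This mechanism is Williamson's \cite{Wi1,Wi2}, and builds on \cite{HW}. Counts of orientations appear for webs in \cite{Ro} and \cite{GLTV}, and the latter paper also produces arbitrary integers from their binary digits.

To pass the exponential range we use each strand about $\log n$ times. The underlying pattern of shuffles followed by simple reflections is the one that produces the Bruhat hypercubes of dimension $\frac n2\log_2n$ of Ellenberg, Libedinsky, Plaza, Simental and Williamson \cite{ELPSW}. A related count for tangencies of curves appears in \cite{PS}. For Theorem \ref{B} we use automorphisms of the graph to split off a computable block of the intersection form.

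\subsection{Structure of the paper}
Section \ref{Prel} recalls leaves and intersection forms. In Section \ref{Net} we introduce networks and compute their intersection forms. In Section \ref{Pack} we fit long graphs into networks of small rank. Theorem \ref{A}(1), Theorem \ref{B} and Corollary \ref{C} are proved in Section \ref{Count}, and Proposition \ref{D} in Section \ref{Up}.

\section{Preliminaries}\label{Prel}

\subsection{Light leaves}
Let $R=\Z[x_1,\dots,x_n]$, let $R_+$ be the ideal generated by the variables, and let $Q$ be the fraction field of $R$. For $s=s_i=(i,i+1)$ put $\alpha_s=x_i-x_{i+1}$ and $\partial_s f=(f-sf)/\alpha_s$. A word $\un w=(t_1,\dots,t_m)$ in the simple reflections has a Bott-Samelson bimodule
$$B_{\un w}=R\otimes_{R^{t_1}}R\otimes\cdots\otimes_{R^{t_m}}R\,(m).$$
Degrees of morphisms refer to the usual grading, in which $\deg x_i=2$. We say \emph{polynomial degree} for the unshifted grading in which $x_i$ has degree one.

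Leaves are built from the morphisms $m_s(f\otimes g)=fg$ and $j_s(f\otimes g\otimes h)=f\partial_s(g)\otimes h$, and from the braid morphisms $f_{st}$, which preserve $1^\otimes=1\otimes\cdots\otimes1$. The adjoint $l^a$ of a leaf is obtained by reversing the order and replacing these morphisms respectively by
$$1\mapsto x_i\otimes1-1\otimes x_{i+1},\qquad f\otimes g\mapsto f\otimes1\otimes g,\qquad f_{ts}.$$
These are the definitions of \cite[\S 3]{Li} with $x_s=\alpha_s/2$. All these morphisms are defined over $\Z$ \cite{EK}.

For a subexpression $e\in\{0,1\}^m$ put $w^e_i=t_1^{e_1}\cdots t_i^{e_i}$. The leaves $l:B_{\un w}\to B_{\un y}$ from $\un w$ to $y$, where $\un y$ is a fixed reduced expression of $y$, are indexed by the set
$$\Sigma(\un w,y)=\{e\mid w_m^e=y\}.$$
The step $i$ is a \emph{down step} if $w_{i-1}^et_i<w_{i-1}^e$. These are the steps where a morphism $j_s$ is used. A leaf with $d$ down steps lowers the polynomial degree by $d$, and its degree is $m-\ell(y)-2d$.

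Define $\ev_e:B_{\un w}\to R$ by $\ev_e(f_0\otimes\cdots\otimes f_m)=\prod_iw_i^e(f_i)$. On $B_{\un y}$ we write $\beta=\ev_{(1,\dots,1)}$. Together the $\ev_e$ give an isomorphism $Q\otimes_RB_{\un w}\cong Q^{\{0,1\}^m}$, for which it suffices to invert the roots. Let $\{\delta_e\}$ be the corresponding basis.

\subsection{Intersection forms}\label{forms}
For leaves $l,l'$ from $\un w$ to $y$ we have $\beta\, l\, l'^a=I(l,l')\beta$, where
$$I(l,l')=I_{\un w,y}(l,l')=\beta\, l\, l'^a(1^\otimes)\in R$$
is homogeneous of degree $\deg l+\deg l'$. In the setting of the introduction $\lambda(l)=I(l,l)$. Let $I^d_{\un w,y}$ be the integer matrix pairing the leaves of degree $d$ with those of degree $-d$. The reduction $\bar I_{\un w,y}$ of $I_{\un w,y}$ modulo $R_+$ is made up of these blocks.

Write $\rk_p$ for the rank over $\mathbb F_p$ and $\rk_0$ for the rank over $\Q$. Let $\{{}^pC'_y\}$ be the $p$-canonical basis and $\{{}^0C'_y\}=\{C'_y\}$ the Kazhdan-Lusztig basis of the Hecke algebra over $\Z[\mathsf v^{\pm1}]$. Each is unitriangular in the standard basis for the Bruhat order. We use the following known formula (\cite[\S6]{EW}, \cite[\S3]{JW}, \cite[\S4]{Wi1}), valid for $p$ prime or zero:
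\begin{equation}\label{mult}
C'_{\un w}:=C'_{t_1}\cdots C'_{t_m}=\sum_{y,d}\rk_p(I^d_{\un w,y})\,\mathsf v^d\;{}^pC'_y .
\end{equation}
Hence $p$ is bad if $\rk_p\bar I_{\un w,y}<\rk_0\bar I_{\un w,y}$ for some $\un w$ and $y$. Conversely, if $p$ is bad, then the rank of some $I^0_{\un w,y}$ with $\un w$ reduced drops modulo $p$ \cite[\S4]{Wi1}. These matrices do not change when $S_n$ is embedded in $S_{n+1}$.

\subsection{A localization formula}
Let $S=S(\un w,y)$ be the image of $B_{\un w}$ in $R^{\Sigma(\un w,y)}$ under the maps $\ev_e$. It is the $R$-algebra generated by the functions $e\mapsto w_i^e(x_j)$. Every $\phi\in S^*=\mathrm{Hom}_R(S,R)$ can be written uniquely as $\sum_e\phi_e\ev_e$, with $e\in\Sigma(\un w,y)$ and $\phi_e\in Q$. Put
$$\pi(e)=\prod_{i=1}^mw_i^e(\alpha_{t_i}),\qquad \pi_y=\prod_{\substack{a<b\\ y^{-1}(a)>y^{-1}(b)}}(x_b-x_a),\qquad\omega(e)=\pi(e)/\pi_y .$$
For any reduced expression of $y$ we have $\pi(1,\dots,1)=\pi_y$. The next lemma is known in substance. Its first assertion is the standard leaves basis of \cite[Proposition 4]{Li}. We include a proof because we need it over $\Z$.

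\begin{lem}\label{loc}
The $R$-module $S$ is free, and the maps $\beta l$ form a basis of $S^*$. Seen as a bilinear form on $S^*$, the intersection form is
$$I(\phi,\psi)=\sum_{e\in\Sigma(\un w,y)}\omega(e)\,\phi_e\psi_e .$$
\end{lem}

\begin{proof}
The map $\beta l$ twists the right action by $y$. It is therefore a combination of the $\ev_e$ with $e\in\Sigma(\un w,y)$, and it factors through $S$.

For $\un j\in\{0,1\}^m$ let $x^{\un j}=x_{i_1}^{j_1}\otimes\cdots\otimes x_{i_m}^{j_m}\otimes1$, where $t_k=s_{i_k}$. Let $\un j$ be the indicator of the down steps of $l$. Since $\partial_{s_i}(x_i)=1$ and $\partial_{s_i}(1)=0$, applying $l$ step by step gives $\beta l(x^{\un j})=1$, and $\beta l(x^{\un j'})=0$ if $\un j'$ is lexicographically smaller than $\un j$. The sequence $\un j$ and the element $y$ determine $e$, because $w_i^e$ and $j_i$ determine $w_{i-1}^e$. So the map from $S$ to $R^{|\Sigma(\un w,y)|}$ given by all the $\beta l$ is onto. It is bijective because $S$ is torsion free of the same rank.

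Now define
\begin{equation}\label{trace}
\Tr(f_0\otimes\cdots\otimes f_m)=f_0\,\partial_{t_1}\bigl(f_1\,\partial_{t_2}(\cdots\partial_{t_m}(f_m))\bigr),\quad\text{so that}\quad\Tr=\sum_{e\in\{0,1\}^m}\frac{\ev_e}{\pi(e)} .
\end{equation}
The pairing $\langle f,g\rangle=\Tr(fg)$ on $B_{\un w}$ is perfect, because $R$ is a Frobenius extension of $R^s$ with trace $\partial_s$.

We claim that $l^a$ is the transpose of $l$ for these pairings. As $\langle f\otimes g,f'\otimes g'\rangle=\langle f\langle g,g'\rangle,f'\rangle$, it is enough to check the three basic morphisms. For $m_s$ the claim is the identity $x_i\partial_s(g)-\partial_s(x_{i+1}g)=g$. For $j_s$ it is the identity $\partial_s(g\,\partial_sh)=\partial_s(g)\partial_s(h)$. The transpose of $f_{st}$ is a bimodule morphism of degree zero, hence a multiple of $f_{ts}$. The multiple is $1$, since both braid morphisms preserve $\delta_{(1,\dots,1)}$, and this vector has the same norm on the two sides of the braid relation.

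Let $\delta=\delta_{(1,\dots,1)}\in Q\otimes B_{\un y}$ and $\psi=\beta l'$. The $\delta_e$ are orthogonal of norm $1/\pi(e)$, so the claim gives $l'^a(\delta)=\sum_e\omega(e)\psi_e\delta_e$. Applying $\phi=\beta l$ gives the formula.
\end{proof}

\section{Networks}\label{Net}

\subsection{Weighted graphs}
A \emph{weighted graph} $\Gamma$ is a finite graph without loops, possibly with multiple edges, together with an integer $k_v\geq1$ for each vertex $v$. Put
$$\kappa=\sum_vk_v,\qquad A(\Gamma)=\Z[h_v]/(h_v^{k_v+1}),\qquad E_\Gamma=\prod_{\text{edges }uv}(h_u+h_v).$$
To \emph{integrate out} a vertex $v$ is to take the coefficient of $h_v^{k_v}$. Integrating out all the vertices gives a map $\int_\Gamma:A(\Gamma)\to\Z$, and the pairing $\int_\Gamma fg$ is perfect. The \emph{form of $\Gamma$} is
$$(f,g)_\Gamma=\int_\Gamma E_\Gamma\, fg .$$
The number $\int_\Gamma E_\Gamma$ counts the orientations of $\Gamma$ in which each vertex $v$ has in-degree $k_v$.

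\subsection{Construction of networks}
We think of a permutation $w$ as putting the \emph{label} $w(j)$ in \emph{position} $j$. Right multiplication by $s_j$ exchanges the labels in positions $j$ and $j+1$.

A \emph{network of rank $N$} consists of the following data.
\begin{itemize}
\item A partition of $\{1,\dots,N\}$ into intervals of size at least two, called \emph{cables}.
\item A word in $S_N$, each letter of which is declared \emph{inner}, \emph{crossing} or \emph{touching}.
\item A weighted graph, each vertex of which was created on some cable. The last vertex created on a cable is its \emph{current} vertex.
\end{itemize}
We write $y$ for the product of the crossing letters. In the permutation $y$, the labels of each cable will always occupy an interval of positions, in increasing order. We call this interval the \emph{slot} of the cable, and we order the cables by their slots. By definition, networks are the objects obtained by the following three rules.

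\smallskip
\textbf{(N0)} A single cable, with the empty word and the empty graph, is a network.

\smallskip
\textbf{(N1)} \emph{Creating a vertex.} Choose a cable, with slot $\{a+1,\dots,a+d\}$. Append the inner letters $s_{a+1},s_{a+2},\dots,s_{a+d-1}$, and create on this cable a new vertex of weight $d-1$.

\smallskip
\textbf{(N2)} \emph{Merging.} Take a first network of rank $N'$ and a second network of rank $N''$. Shift the second one by $N'$ and concatenate the two words. Choose a shuffle of the two ordered lists of cables. Append, as crossing letters, a reduced expression of the permutation that rearranges the slots according to this shuffle, preserving the order inside each slot.

Finally choose any number of pairs $(C',C'')$ in which $C'$ is a cable of the first network, $C''$ is a cable \emph{of size two} of the second, $C'$ now immediately precedes $C''$, and both have a current vertex. For each chosen pair append the touching letter $s_j$, where $j$ is the last position of the slot of $C'$, and join the two current vertices by an edge.

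\smallskip
Given cables $C'_1<\dots<C'_t$ of the first network and $C''_1<\dots<C''_t$ of the second, there is always a shuffle in which each $C'_i$ immediately precedes $C''_i$.

Let $W_J$ be the standard parabolic subgroup that preserves every cable, and let $w_J$ be its longest element. The \emph{completed word} $\un w$ of a network is its word followed by a reduced expression of $y^{-1}w_Jy$, the permutation that reverses every slot. These last letters are declared inner. We put $\hat y=w_Jy$.

\subsection{Two lemmas}

\begin{lem}\label{red}
If the graph of a network has no isolated vertex, then its completed word is reduced.
\end{lem}

\begin{proof}
We follow the product of \emph{all} the letters along the construction. We show that the word remains reduced, and that the labels found in each slot are increasing, with one exception. If the current vertex of the cable has no edge yet, they read $c_2,\dots,c_d,c_1$ with $c_1<\dots<c_d$.

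A vertex that is no longer current receives no more edges. So, by hypothesis, (N1) is only applied to increasing slots. It moves the smallest label to the end, and each of its letters increases the length.

In (N2), each new letter moves a label $\leq N'$ to the right of a label $>N'$, and so increases the length. The crossing letters transport the contents of the slots. A touching letter replaces the last label in the slot of $C'$ by a label larger than all the others in that slot. It also replaces the first of the two labels in the slot of $C''$ by a label smaller than the other one. Both slots are increasing afterwards.

At the end all the slots are increasing, so the letters that reverse them also increase the length.
\end{proof}

Call a subexpression \emph{tame} if it takes all the crossing letters and none of the touching letters.

\begin{lem}\label{tame}
A subexpression of the word (or of the completed word) of a network has its product in $W_Jy$ if and only if it is tame.
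\end{lem}

\begin{proof}
We use induction on the construction. Right multiplication by an appended inner letter preserves the coset $W_Jy$, so only (N2) needs an argument. Tame subexpressions clearly have their product in $W_Jy$.

Conversely, let $e$ have its product in $W_Jy$. For a permutation, let $H(j)$ be the number of labels $>N'$ in the first $j$ positions. A letter $s_j$ changes only $H(j)$, and changes it by at most one. Follow the partial products of $e$. Before the new letters of (N2) we have $H=0$. At the end $H$ equals the function $H_y$ of $y$. Among the new crossing letters, $s_j$ occurs exactly $H_y(j)$ times.

If $s_j$ is not one of the new touching letters, it follows that $e$ takes all the new letters $s_j$.

Now let $s_j$ be a new touching letter. Position $j+1$ of $y$ begins the slot of a cable of size two of the second network. Hence $s_{j+1}$ exists, it is not a new touching letter, and $H_y(j+1)=H_y(j)+1$. Just after the last crossing letter $s_{j+1}$ we have $H(j+1)=H_y(j)+1$, and therefore $H(j)\geq H_y(j)$. This happens before the new touching letters, so again $e$ takes all the new crossing letters $s_j$.

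Thus $H=H_y$ already after the crossing letters. Each touching letter taken would increase its own value $H(j)$, so none is taken. The parts of $e$ in the two original words then have their products in the corresponding cosets, and they are tame by induction.
\end{proof}

\subsection{The intersection form of a network}

\begin{thm}\label{main}
Consider a network with graph $\Gamma$ and completed word $\un w$.
\begin{enumerate}
\item The form $(-1)^\kappa(\ ,\ )_\Gamma$ on $A(\Gamma)$ is an orthogonal direct summand of $\bar I_{\un w,\hat y}$ over $\Z$.
\item If $\Gamma$ has exactly $\kappa$ edges, then there is exactly one leaf $l$ of degree zero from $\un w$ to $\hat y$, and $I(l,l)=(-1)^\kappa\int_\Gamma E_\Gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: reduction to the inner letters.} Let $y_i$ be the product of the crossing letters among $t_1,\dots,t_i$. If $t_i$ is inner, then $y_it_iy_i^{-1}$ is a simple reflection of $W_J$, with simple root $y_i(\alpha_{t_i})$. These reflections form a word $\win$ in $W_J$.

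Tame subexpressions $e$ of $\un w$ correspond to arbitrary subexpressions of $\win$, and $w_i^e=g_i^ey_i$, where $g_i^e\in W_J$ is the corresponding partial product for $\win$. By Lemma \ref{tame} we can identify
$$\Sigma:=\Sigma(\un w,\hat y)=\Sigma(\win,w_J),\qquad S:=S(\un w,\hat y)=S(\win,w_J).$$
Let $\omega$ and $\omega^{\mathrm{in}}$ be the functions on $\Sigma$ that Lemma \ref{loc} attaches to the two words.

For a vertex $v$ define $h_v\in S$ by $h_v(e)=w_i^e(x_{a+d})$, where $t_i=s_{a+d-1}$ is the last letter of the step (N1) that created $v$. As long as $v$ is current, $h_v(e)$ is the variable indexed by the last label in the slot of its cable $C_v$. In particular
\begin{equation}\label{rel}
\prod_{j\in C_v}(h_v-x_j)=0 .
\end{equation}

We now compute $\pi(e)$ for $\un w$. The inner letters contribute the value of $\pi(e)$ for $\win$. The crossing letters of a merge contribute $\prod(x_b-x_a)$, where $a\in C'$, $b\in C''$, and $(C',C'')$ runs over the pairs of cables exchanged by the shuffle. All the merges together give $\pi_y=\pi_{\hat y}/\pi_{w_J}$. The touching letter of an edge $uv$, with $C''=C_v=\{j,j+1\}$, contributes $h_u-(x_j+x_{j+1}-h_v)$. Hence
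\begin{equation}\label{omega}
\omega=\mathcal E\,\omega^{\mathrm{in}},\qquad\text{where }\mathcal E\in S\text{ and }\ \mathcal E\equiv\prod_{\text{edges }uv}(h_u+h_v)\pmod{R_+S}.
\end{equation}

\emph{Step 2: duality.} Only elements of $W_J$ appear in \eqref{mult} for $\win$, and $w_J$ is the largest of them. So the coefficient of ${}^pC'_{w_J}$ equals the coefficient of the standard basis element of $w_J$, which is $|\Sigma|$ at $\mathsf v=1$. Thus $\bar I_{\win,w_J}$ is invertible modulo every prime. The determinant of $I_{\win,w_J}$ is homogeneous, so it is $\pm1$.

This form therefore gives an isomorphism $S^*\to S^{**}=S$. By Lemma \ref{loc}, it sends $\phi$ to the function $e\mapsto\omega^{\mathrm{in}}(e)\phi_e$. Put
$$\int f=\sum_{e\in\Sigma}f(e)/\omega^{\mathrm{in}}(e).$$
The inverse isomorphism sends $f\in S$ to the functional $g\mapsto\int fg$. In particular $\int$ maps $S$ to $R$. Under this identification, Lemma \ref{loc} and \eqref{omega} give
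\begin{equation}\label{euler}
I_{\un w,\hat y}(f,g)=\int\mathcal E fg\qquad(f,g\in S).
\end{equation}

\emph{Step 3: integrals of monomials.} Write $\win=\un w'\un w''$, where $\un w''$ is the final reduced expression of $w_J$. Let $\Delta$ be the product of the positive roots of $W_J$. Comparing \eqref{trace} with the formula $\partial_{w_J}f=\sum_{g\in W_J}g(f/\Delta)$ gives
$$\sum_{e''\in\Sigma(\un w'',g)}1/\pi(e'')=1/g(\Delta).$$
If $e'$ is a subexpression of $\un w'$ with product $g'$, then $\pi(e'e'')=\pi(e')\,g'(\pi(e''))$. We sum over $e''\in\Sigma(\un w'',g'^{-1}w_J)$ and use $w_J(\Delta)=\pi_{w_J}$. This shows that $\int f=\Tr(f)$ for every $f$ coming from $B_{\un w'}$.

Now $\partial_{s_1}\cdots\partial_{s_{d-1}}(x_d^{\,a})=(-1)^{d-1}\mathsf h_{a-d+1}(x_1,\dots,x_d)$, where $\mathsf h_i$ is the complete symmetric polynomial (zero for $i<0$). Symmetric polynomials in the variables of a cable commute with the Demazure operators of $W_J$. So we can evaluate $\Tr$ one vertex at a time, starting from the last one, and we get
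\begin{equation}\label{mono}
\int\prod_vh_v^{a_v}=\prod_v(-1)^{k_v}\,\mathsf h_{a_v-k_v}(x_j:j\in C_v).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{rel} there is a ring homomorphism $A(\Gamma)\to\bar S=S/R_+S$. By \eqref{mono}, the functional $\int$ pulls back to $(-1)^\kappa\int_\Gamma$, whose pairing is perfect. So the homomorphism is injective and $\bar S=A(\Gamma)\oplus A(\Gamma)^\perp$ as $A(\Gamma)$-modules. The image of $\mathcal E$ in $\bar S$ is $E_\Gamma\in A(\Gamma)$, so the two summands are also orthogonal for the reduction of \eqref{euler}. This proves (1).

The functional $\int$ lowers the polynomial degree by $\kappa$. So a leaf with $d$ down steps corresponds to an element of $S$ of polynomial degree $\kappa-d$. If $\Gamma$ has $\kappa$ edges, then $\un w$ has $\ell(\hat y)+2\kappa$ letters, and this leaf has degree $2(\kappa-d)$. The leaves give a homogeneous $R$-basis of $S$. The ring $S$ is nonnegatively graded, with $\Z\cdot1$ in degree zero. Hence exactly one leaf has degree zero, and it corresponds to $\pm1$. Part (2) follows from \eqref{euler} and \eqref{mono}.
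\end{proof}

For example, a cycle with four vertices of weight one is the graph of a network of rank $8$, and it has two admissible orientations. This recovers Braden's result that $2$ is bad for $S_8$ (see the introduction of \cite{Wi1}).

\section{Long graphs in small rank}\label{Pack}

We say that a weighted graph has \emph{width at most $\theta$} if all its weights and degrees are at most $\theta$, and its vertices can be numbered $1,\dots,m$ so that adjacent vertices differ by at most $\theta$. Let $\Gamma^\circ$ be obtained from $\Gamma$ by replacing each edge by a path with two new interior vertices of weight one.

\begin{prop}\label{pack}
If $\Gamma$ has width at most $\theta$ and $m\geq2$ vertices, then $\Gamma^\circ$ is the graph of a network of rank $O(m/\log m)$, where the constant depends only on $\theta$.
\end{prop}

\begin{proof}
We first describe an operation that we call \emph{joining}. Let $\mathcal M$ be a network in which $u_1,v_1,\dots,u_t,v_t$ are distinct current vertices, appearing in this order. Take two other networks, and choose $t$ cables of size two in each. On these cables create, in order, vertices $c_1,\dots,c_t$ in one network and $c'_1,\dots,c'_t$ in the other. Merge these two networks, adding the edges $c_ic'_i$. The new vertices now appear in the order $c_1,c'_1,\dots,c_t,c'_t$. Then merge $\mathcal M$, as first network, with the result, adding the edges $u_ic_i$ and $v_ic'_i$. In this way each $u_i$ is joined to $v_i$ by a subdivided edge. The current vertices of the cables of $\mathcal M$, and their order, have not changed.

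Color each edge $\{i<j\}$ of $\Gamma$ by the class of $i$ modulo $\theta+1$, together with its index among the edges whose smaller endpoint is $i$. This uses at most $q=\theta(\theta+1)$ colors, and two edges of the same color span disjoint intervals. Put $K=\theta+2q$.

For an interval $T$ of vertices, let $\Gamma[T]$ be the induced subgraph. A \emph{boundary vertex} of $T$ is a vertex of $T$ with a neighbor outside $T$. There are at most $2\theta$ of them.

\smallskip
\emph{Claim.} There are numbers $N_d=O(K^d)$, for $d\geq0$, with the following property. For every interval $T$ with $|T|\leq dK^{d-1}$ there is a network of rank at most $N_d$ with graph $\Gamma[T]^\circ$. In it, $K^d$ cables of each size $2,\dots,\theta+1$ are marked as \emph{reusable}, and every boundary vertex of $T$ is the current vertex of a cable that is not reusable.

\smallskip
For $d=0$ the interval is empty, and we merge one cable of each size.

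Suppose that the claim holds for $d$, and let $|T|\leq(d+1)K^d$. Cut $T$ into consecutive, possibly empty, intervals $T_0,T_1,\dots,T_K$ with $|T_0|\leq K^d$ and $|T_j|\leq dK^{d-1}$ for $j\geq1$. Let $\mathcal N_1,\dots,\mathcal N_K$ be networks for $T_1,\dots,T_K$ given by the claim. We build the part $T_0$ on their reusable cables.

\begin{enumerate}
\item For $1\leq k\leq\theta$, create the non-boundary vertices of $T_0$ of weight $k$, in increasing order, on distinct reusable cables of size $k+1$ of $\mathcal N_k$. Create each boundary vertex of $T_0$ on a new cable of its own. Merge $\mathcal N_1,\dots,\mathcal N_\theta$ and these new cables without adding edges, choosing the shuffles so that the vertices of $T_0$ appear in increasing order.
\item For each of the $q$ colors, add all the edges of $\Gamma[T_0]$ of that color by one joining. There are at most $K^d$ such edges. For each color we use the reusable cables of size two in two of the $2q$ remaining networks $\mathcal N_j$. After this step all the $\mathcal N_j$ have been merged.
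\item At most $K\theta^2$ edges join two different intervals $T_j$. Their endpoints are boundary vertices, so they are still current. Add each of these edges by a joining that uses two new cables of size two.
\end{enumerate}

The graph of the resulting network is $\Gamma[T]^\circ$. We keep as reusable exactly the reusable cables of the $\mathcal N_j$, which gives $K^{d+1}$ of each size. A boundary vertex of $T$ is a boundary vertex of some $T_j$, so it is current on a cable that is not reusable. The rank is at most
$$N_{d+1}=KN_d+2\theta(\theta+1)+4K\theta^2 .$$
This recursion gives $N_d=O(K^d)$ and proves the claim.

Finally take the least $d$ with $m\leq dK^{d-1}$. Then $d\geq2$, $\log m=O(d)$ and $(d-1)K^{d-2}<m$. Hence $K^d=O(m/\log m)$.
\end{proof}

We will use the proposition in the following form.

\smallskip
$(*)$ \emph{For each $\theta$ there is $\varepsilon>0$ such that, for large $n$, if $\Gamma$ has width at most $\theta$ and between $2$ and $\varepsilon n\log n$ vertices, then $\Gamma^\circ$ is the graph of a network of rank at most $n$.}

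\section{Counterexamples to Lusztig's conjecture}\label{Count}

\subsection{Two rules of calculation}
From now on we use the same symbol for a vertex $v$ and for its variable $h_v$.

Consider a subdivided edge $u,c,c',v$. Integrating out $c$ and $c'$ in $f\cdot(u+c)(c+c')(c'+v)$ gives
\begin{equation}\label{sub}
u+v\ \text{ if }f=1,\qquad uv\ \text{ if }f=c\text{ or }c',\qquad 0\ \text{ if }f=c^2,\ cc'\text{ or }c'^2 .
\end{equation}
In particular $\int_{\Gamma^\circ}E_{\Gamma^\circ}=\int_\Gamma E_\Gamma$. Define the \emph{excess} of a weighted graph as $\kappa$ minus the number of edges. Subdividing does not change it.

Let $v_1,\dots,v_t$ be vertices, with $t\geq2$ and repetitions allowed. To \emph{impose} the linear form $v_1+\dots+v_t$ is to add a new vertex $h$ of weight $t-1$ and the $t$ edges $hv_i$. Integrating out $h$ in $\prod_i(h+v_i)$ gives back this linear form. Imposing a form lowers the excess by one.

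\subsection{Proof of Theorem \ref{A}(1)}\label{binary}
Let $b\geq1$ have binary expansion $1\epsilon_1\cdots\epsilon_k$. Take vertices $\xi_i,\eta_i$ of weight one, for $0\leq i\leq k$. Impose the form $\xi_0+\eta_0$ and, for $1\leq i\leq k$, the two forms
$$\xi_{i-1}+\xi_i+\epsilon_i\eta_i,\qquad\eta_{i-1}+2\eta_i .$$
Call this graph $\Gamma_b$. Its excess is one. For any integer $a$, the coefficient of $\xi_{i-1}\eta_{i-1}$ in
$$(\xi_{i-1}+a\eta_{i-1})(\xi_{i-1}+\xi_i+\epsilon_i\eta_i)(\eta_{i-1}+2\eta_i)$$
is $\xi_i+(2a+\epsilon_i)\eta_i$. So integrating out all the vertices except $\xi_k$ and $\eta_k$ turns $E_{\Gamma_b}$ into
\begin{equation}\label{state}
\xi_k+b\,\eta_k .
\end{equation}

Given $m\geq2$, take $b=m-1$ and impose in addition the form $\xi_k+\eta_k$. The resulting graph $\Gamma$ has excess zero, and $\int_\Gamma E_\Gamma=m$. It has $O(\log m)$ vertices and none is isolated. Numbering the vertices by increasing $i$ shows that its width is bounded by an absolute constant.

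If $c$ is small enough and $m\leq n^{cn}$, then by $(*)$ the graph $\Gamma^\circ$ comes from a network of rank at most $n$. Its completed word is reduced by Lemma \ref{red}. By Theorem \ref{main}(2) it has a unique leaf $l$ of degree zero to $\hat y$, and $|\lambda(l)|=m$. \hfill$\Box$

\subsection{Proof of Theorem \ref{B}}
We know that $2$ is bad. So let $p$ be an odd prime factor of $G(r,b)$, and work over $\Lambda=\Z[1/2]$.

\subsubsection{The graph}
Start from $\Gamma_b$. For each $i=k+1,\dots,k+r$ add a \emph{block} consisting of the following new items (we omit the index $i$ on $u_j$, $z$ and $\bar z$):
\begin{itemize}
\item vertices $\xi_i,\eta_i$ of weight one, and vertices $u_0,u_1,u_2$ of weights $1,2,2$;
\item two vertices $z,\bar z$ of weight two, each joined to $u_0$, $u_1$ and $u_2$;
\item the three imposed forms
\begin{equation}\label{three}
2\eta_{i-1}+u_0,\qquad\xi_{i-1}+\xi_i+u_2,\qquad\xi_{i-1}+\eta_i+u_1 .
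\end{equation}
\end{itemize}
Finally impose $9\xi_{k+r}+\eta_{k+r}$, and call the result $\Gamma$.

Each block raises the excess by $11-6-3=2$, so $\Gamma$ has excess $2r$. It has bounded width and $O(r+\log b)$ vertices. By $(*)$, Theorem \ref{main}(1) and \eqref{mult}, it is enough to find an orthogonal summand over $\Lambda$ of the form of $\Gamma^\circ$ whose determinant is nonzero and divisible by $p$. Indeed, the rank of that summand drops modulo $p$, and the rank of its complement cannot increase.

\subsubsection{Splitting by symmetries}
Each block gives an involution of $\Gamma^\circ$. It exchanges $z$ and the six subdivision vertices on its edges with $\bar z$ and the corresponding six vertices. We write $D\mapsto\bar D$ for its action. These $r$ involutions commute and preserve the form, so their joint eigenspaces are mutually orthogonal. Moreover the form pairs polynomial degree $j$ only with polynomial degree $2r-j$. Hence the elements of degree $r$ that are odd under all $r$ involutions form an orthogonal summand.

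An element that is odd under one involution has positive degree in the variables moved by it. So this summand is $U^{\otimes r}$, where $U$ is the module of differences $D-\bar D$, with
$$D=\rho z+\sum_{j=0}^2(\gamma_jc_j+\gamma_j'c'_j),\qquad \rho,\gamma_j,\gamma'_j\in\Lambda .$$
Here $c_j,c'_j$ are the subdivision vertices of the edge $zu_j$. No other variable appears in the elements of $U^{\otimes r}$. By \eqref{sub}, the subdivision of all the other edges can therefore be ignored.

\subsubsection{The contribution of one block}
Let $[f]$ be the result of multiplying $f$ by the factors of the three subdivided edges at $z$, and then integrating out $z$ and the six vertices $c_j,c'_j$. Put $t_j=\gamma_j+\gamma'_j$ and
$$d_j=\rho+t_0+t_1+t_2-t_j,\qquad\nu=\rho^2+2\rho(t_0+t_1+t_2)+2(t_0t_1+t_0t_2+t_1t_2).$$
By \eqref{sub}, a factor $c_j$ or $c_j'$ in $f$ replaces $z+u_j$ by $zu_j$ in the product $\prod_j(z+u_j)$, and two such factors on the same edge give zero. Taking the coefficient of $z^2$, we find
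$$[1]=u_0+u_1+u_2,\qquad[D]=d_0u_1u_2+d_1u_0u_2+d_2u_0u_1,\qquad[D^2]=\nu\,u_0u_1u_2 .$$
Doing this for both $z$ and $\bar z$, and using $u_0^2=0$, we see that $(D-\bar D)^2$ contributes
\begin{equation}\label{site}
2[1][D^2]-2[D]^2=-2\,\bigl(C_0\,u_1^2u_2^2+C_1\,u_0u_1u_2^2+C_2\,u_0u_1^2u_2\bigr),
\end{equation}
where $C_0=d_0^2$, $C_1=2d_0d_1-\nu$ and $C_2=2d_0d_2-\nu$. In terms of $X=\rho+2t_2$ and $Y=\rho+2t_1$, these quadratic forms on $U$ are
\begin{equation}\label{Cs}
C_0=\tfrac14(X+Y)^2,\qquad C_1=\tfrac12(X^2+\rho^2),\qquad C_2=\tfrac12(Y^2+\rho^2).
\end{equation}
We use the same letters for the associated symmetric bilinear forms. Multiplying \eqref{site} by $u_j$ and integrating out $u_0,u_1,u_2$ gives $-2C_j$. Multiplying instead by a monomial in the $u_j$ of degree other than one gives zero.

\subsubsection{The recursion}
We claim that integrating out the part of the graph up to the $j$-th block, except for $\xi_{k+j}$ and $\eta_{k+j}$, leaves
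$$(-2)^j(\sA_j\,\xi_{k+j}+\sB_j\,\eta_{k+j}),$$
where $\sA_j$ and $\sB_j$ are the bilinear forms on $U^{\otimes j}$ defined by $\sA_0=1$, $\sB_0=b$ and
\begin{equation}\label{rec}
\sA_j=2\sA_{j-1}\otimes C_1+\sB_{j-1}\otimes C_0,\qquad\sB_j=2\sA_{j-1}\otimes C_2+\sB_{j-1}\otimes C_0 .
\end{equation}
For $j=0$ this is \eqref{state}. For the inductive step put $i=k+j$. The only terms of the product of the forms \eqref{three} that contribute are those of degree one in $\xi_{i-1},\eta_{i-1}$ and of degree one in $u_0,u_1,u_2$. Their sum is
$$2\eta_{i-1}(\xi_iu_1+\eta_iu_2)+\xi_{i-1}u_0(\xi_i+\eta_i),$$
and this gives \eqref{rec}. Taking the last imposed form into account, we conclude that the form of $\Gamma^\circ$ on $U^{\otimes r}$ is $(-2)^r(\sA_r+9\sB_r)$.

Let $V\subset U$ have the basis $\frac12(c_2-\bar c_2)$, $\frac12(c_1-\bar c_1)$. On $V$ we have $\rho=0$, and $X,Y$ are the coordinates. By \eqref{Cs}, the decomposition $U=V\oplus\{X=Y=0\}$ is orthogonal for $C_0$, $C_1$ and $C_2$. So $V^{\otimes r}$ is an orthogonal summand, and from now on we restrict $\sA_j$ and $\sB_j$ to $V^{\otimes j}$. The recursion becomes
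$$\sA_j=\sA_{j-1}\otimes X^2+\tfrac14\sB_{j-1}\otimes(X+Y)^2,\qquad\sB_j=\sA_{j-1}\otimes Y^2+\tfrac14\sB_{j-1}\otimes(X+Y)^2 .$$
Any two of $X$, $Y$ and $X+Y$ are independent, so by induction $\sA_j$ and $\sB_j$ are positive definite. In particular $\det(\sA_r+9\sB_r)\neq0$.

\subsubsection{The determinant}
For scalars $s,t$ put $\sigma=(s+t)/4$. Then
$$s\sA_j+t\sB_j=\begin{pmatrix}s\sA_{j-1}+\sigma\sB_{j-1}&\sigma\sB_{j-1}\\ \sigma\sB_{j-1}&t\sA_{j-1}+\sigma\sB_{j-1}\end{pmatrix}.$$
After multiplication by $\sA_{j-1}^{-1}$ the four blocks commute. Therefore
$$\det(s\sA_j+t\sB_j)=\det(\sA_{j-1})\,\det\Bigl(st\,\sA_{j-1}+\tfrac{(s+t)^2}4\,\sB_{j-1}\Bigr).$$
The map $(s,t)\mapsto(st,(s+t)^2/4)$ sends $((a-1)^2,(a+1)^2)$ to $((a^2-1)^2,(a^2+1)^2)$. The pair $(1,9)$ corresponds to $a=2$. Applying the formula $r$ times gives
$$\det(\sA_r+9\sB_r)=G(r,b)\prod_{j=0}^{r-1}\det\sA_j .$$
Each $\det\sA_j$ lies in $\Lambda$. So this nonzero determinant is divisible by $p$, as required. \hfill$\Box$

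\subsection{Proof of Corollary \ref{C}}
Let $r$ be the largest integer with $2^{(A+2)r}\leq n^{cn}$, and put $q=(2^{2^r}+1)^2$. The number $(2^{2^r}-1)^2$ is coprime to $q$, smaller than $q$, and not prime. By (H), for large $n$ its class modulo $q$ contains a prime $G(r,b)$ with $1\leq b\leq(\log q)^A\leq2^{(A+1)r}$. This prime is bad for $S_n$ by Theorem \ref{B}. It is larger than $2^{2^{r+1}}$, and $2^{r+1}>n^{cn/(A+2)}$. \hfill$\Box$

\section{Small forms see few primes}\label{Up}

In this section we prove Proposition \ref{D}. By \eqref{mult}, the ranks of the intersection forms do not depend on the paths of braid moves chosen in the construction of the leaves. Their sizes do not depend on them either. We therefore choose shortest paths. These have $O(n^4)$ moves, commutations included \cite{AD}.

\begin{lem}\label{entries}
With this choice, if $\un w$ is a reduced expression in $S_n$, then the entries of $I^0_{\un w,y}$ have absolute value at most $2^{O(n^7)}$.
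\end{lem}

\begin{proof}
The morphism $l\,l'^a$ is a composition of $O(n^6)$ morphisms $\mathrm{id}\otimes g\otimes\mathrm{id}$, where $g$ is a basic morphism or an adjoint of one. In the bases $\{\delta_e\}$, each of these has at most $8$ nonzero entries in each column. Up to renaming the variables, these entries belong to a fixed finite list of rational functions whose denominators are products of roots. At the point $x_a=a$ they are therefore bounded by $n^{O(1)}$. The integer $I(l,l')$ is an entry of the product of these matrices, and it can be computed at this point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{D}]
Fix $y\in S_n$. Let $\mathcal X$ be the set of reduced expressions $\un w$ for which $I^0_{\un w,y}$ has at most $D$ rows. The coefficients of $C'_{\un w}$ in the normalized standard basis involve only powers $\mathsf v^d$ with $|d|\leq\binom n2$. So the elements $C'_{\un w}$, for $\un w\in\mathcal X$, span a $\Q$-vector space of dimension at most $n^2\,n!$. Choose $\un w_1,\dots,\un w_M\in\mathcal X$ giving a basis of this space.

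Let $\mu_i$ be a nonzero minor of largest size of $I^0_{\un w_i,y}$, with $\mu_i=1$ if this matrix has rank zero. Its size is at most $\min(D,2^{n^2})$, so $|\mu_i|\leq2^{O(Dn^7)}$ by Lemma \ref{entries}.

For $p$ prime or zero, let $\phi_p$ be the $\Q$-linear functional on the Hecke algebra (tensored with $\Q$) that takes the coefficient of $\mathsf v^0\,{}^pC'_y$ in the $p$-canonical basis. By \eqref{mult} we have $\phi_p(C'_{\un w})=\rk_pI^0_{\un w,y}$. If $p$ divides none of the $\mu_i$, then $\phi_p$ and $\phi_0$ agree on all the $C'_{\un w_i}$. By linearity they agree on $C'_{\un w}$ for every $\un w\in\mathcal X$, so none of these ranks drops modulo $p$.

Thus every prime that is $D$-visible at $y$ divides $\mu_1\cdots\mu_M$. Letting $y$ vary, we see that the product of all the $D$-visible primes is at most $2^{O(Dn^9(n!)^2)}$. By Stirling's formula this is at most $2^{Dn^{2n}}$ for large $n$.
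\end{proof}

Every element of $\mathcal F_n$ is $1$-visible, so $2^{|\mathcal F_n|}\leq2^{n^{2n}}$. This proves Theorem \ref{A}(2).

\end{document}
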